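\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\Aff}{{\mathbb A}}
\newcommand{\cI}{{\mathscr I}}
\newcommand{\cO}{{\mathscr O}}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\sk}{sk}
\DeclareMathOperator*{\colim}{colim}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{clm}[thm]{Claim}
\newtheorem{cnj}[thm]{Conjecture}
\newtheorem{crl}[thm]{Corollary}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{expl}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
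\numberwithin{equation}{section}

\begin{document}
\title{Vanishing of motivic cohomology for curves over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that the rational motivic cohomological dimension of a field grows by at most $\delta-1$ in an extension of degree $\delta$. It follows that every curve over a number field, and every surface over a finite field, has finite rational motivic cohomological dimension. For elliptic and hyperelliptic curves over number fields we obtain vanishing in all degrees greater than $3$ and all weights, which is the range predicted by Beilinson's conjectures.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $X$ be a smooth variety over a field, or the spectrum of a field. Its rational motivic cohomology groups are the eigenspaces of the Adams operations on algebraic $K$-theory:
\begin{equation}
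H^p(X,\QQ(q))\cong K_{2q-p}(X)^{(q)}_{\QQ}.
\end{equation}
The \emph{rational motivic cohomological dimension} of $X$ is
\begin{equation}
\cd X:=\sup\{p\mid H^p(X,\QQ(q))\neq 0\text{ for some }q\}.
\end{equation}
The Kronecker dimension of a finitely generated field is its transcendence degree over the prime field, increased by $1$ in characteristic $0$. The following statement is part of Beilinson's conjectures on mixed motives, see~\cite{beil,jannsen,kahn}.
\begin{cnj}\label{cnj:beil}
If $E$ is a finitely generated field of Kronecker dimension $d$ then $\cd E\le d$. If $X$ is a smooth variety over a number field then $\cd X\le 2\dim X+1$.
\end{cnj}
For $d\le 1$ the first assertion follows from theorems of Quillen~\cite{quillen}, Borel~\cite{borel} and Harder~\cite{harder}, and localization extends it to rational function fields in one variable over global fields. Further cases in positive characteristic come from varieties which have a finite-dimensional motive and satisfy the Tate conjecture, see~\cite{kahn}.

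For a curve $C$ of positive genus over a number field much less is known. One has $H^p(C,\QQ(q))=0$ for $p>q+1$, see~\cite{soule}, but this bound grows with the weight. On the diagonal $p=q$ the motivic cohomology of a field is Milnor $K$-theory. Here Bass and Tate~\cite{basstate} showed that for an extension $E/F$ of degree $\delta$ the $K_*^M(F)$-module $K^M_*(E)$ is generated by symbols of length less than $\delta$, at least when the extension is simple, and Becher~\cite{becher} improved the bound. Hence $H^q(C,\QQ(q))=0$ for large $q$. For $p=q-1$ Bolbachan~\cite{bolbachan} has described the motivic cohomology of a field of characteristic $0$ by an explicit complex. To our knowledge it was not known that $\cd C$ is finite for any curve of positive genus over a number field.

Our main result, proved in Section~\ref{sec:chern}, gives the bound of Bass and Tate in all weights.
\begin{thm}\label{thm:main}
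Let $E/F$ be a field extension of finite degree $\delta$, and let $r\ge 1$. Suppose that $H^r(F,\QQ(q))=0$ for all $q$. Then $H^p(E,\QQ(q))=0$ for all $p\ge r+\delta-1$ and all $q$. In particular
\begin{equation}
\cd E\le\cd F+\delta-1.
\end{equation}
\end{thm}
The case $\delta=1$ is not empty. It says that if the motivic cohomology of a field vanishes in one positive degree then it vanishes in every higher degree. In Section~\ref{sec:appl} we will deduce the following results.
\begin{thm}\label{thm:curves}
Let $k$ be an algebraic extension of $\QQ$, and let $C$ be a smooth connected curve over $k$ with a map of degree $\delta\ge 2$ to $\PP^1_k$. Then
\begin{equation}
H^p(C,\QQ(q))=H^p(k(C),\QQ(q))=0\qquad\text{for all $p\ge\delta+2$ and all $q$.}
\end{equation}
Thus the weights occurring in $K_n(C)_{\QQ}$ are at most $(n+\delta+1)/2$.
\end{thm}
\begin{crl}\label{crl:hyp}
If $C$ is a projective elliptic or hyperelliptic curve over a number field then $\cd C=3$.
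\end{crl}
\begin{thm}\label{thm:surfaces}
Let $X$ be a smooth connected surface over a finite field, with a dominant rational map of degree $\delta$ to $\PP^2$. Then $H^p(X,\QQ(q))=0$ for all $p\ge\delta+2$ and $q\ge 3$. In particular $\cd X$ is finite.
\end{thm}
We do not prove Conjecture~\ref{cnj:beil} in general. Corollary~\ref{crl:hyp} is its second assertion for elliptic and hyperelliptic curves. For fields of Kronecker dimension $2$ we prove that $\cd$ is finite, with the bound $\delta+1$ in place of $2$. All results are unconditional; in particular we do not assume the Beilinson--Soul\'e vanishing conjecture.

The proof goes as follows. Every class in $H^p(E,\QQ(q))$ is a Chern class evaluated on a homology class of $\GL_N(E)$. We compute it by covering a projective space with complements of hyperplane arrangements, and we find that it factors through a composition of $p$ extension classes of a special kind. Each of them splits once one trivializes the motivic path torsors of the punctured lines over $E$. The difference of two elements of $E$ depends $F$-linearly on them, so all these punctured lines extend to the complement of an arrangement in $\Aff^{\delta-1}_F$. This forces a long enough composition to vanish.

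The idea of expressing motivic Chern classes through configurations of hyperplanes is due to Beilinson, Goncharov, Schechtman and Varchenko~\cite{bgsv}; see also~\cite{gonch}. The arrangements that we use are the fibre-type arrangements of Falk and Randell~\cite{falkrandell}, and for motivic path torsors see~\cite{delgon,levine}. The last step is a motivic version of the Berstein--Schwarz estimate in the theory of Lusternik--Schnirelmann category, see~\cite{clot}.

\subsection{Conventions and notation}
We work in the derived $\infty$-category of $\ZZ$-graded $\QQ$-vector spaces. The extra grading is called \emph{weight}, and $M_k$ is the part of $M$ of weight $k$. The twist $M(j)$ is defined by $M(j)_k=M_{k+j}$. Degrees are cohomological, $H_i:=H^{-i}$, and $H^p(M)$ denotes cohomology in all weights. Tensor products, colimits and duals are derived.

An \emph{algebra} is a commutative algebra object $B$ with $B_k=0$ for $k<0$ and $B_0=\QQ$. It has an augmentation $B\to\QQ$, unique up to contractible choice. For a $B$-module $M$ we let $\omega(M):=M\otimes_B\QQ$. The functor $\omega$ commutes with colimits, with tensor products and with extension of scalars.

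\section{Preliminaries}
\subsection{}\label{subsec:cells}
Let $B$ be an algebra and let $M$ be a $B$-module whose weights are bounded below. If $k$ is the lowest weight then $\omega(M)_k=M_k$, and the cone of $B\otimes M_k\to M$ has weights greater than $k$. Iterating we get an exhaustive increasing filtration $M_{\le k}$ of $M$, zero for $k\ll0$, with
\begin{equation}\label{cells}
M_{\le k}/M_{\le k-1}\simeq B\otimes\omega(M)_k.
\end{equation}
The filtration and~\eqref{cells} are functorial. Indeed $M_{\le k}$ is the coreflection of $M$ in the localizing subcategory generated by the $B(-j)$ with $j\le k$, whose right orthogonal consists of the modules with weights greater than $k$. The filtration also commutes with extension of scalars. By~\eqref{cells}, a map $f$ between modules with weights bounded below is an equivalence if $\omega(f)$ is.
\begin{dfn}
A $B$-module $M$ is \emph{flat} if its weights are bounded below and $\omega(M)$ is concentrated in degree $0$. It is \emph{free} if moreover $M\simeq B\otimes\omega(M)$.
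\end{dfn}
\begin{lmm}\label{lmm:flat}
Let $f\colon M\to M'$ be a map of flat $B$-modules.
\begin{enumerate}
\item If $M$ is free and $\omega(f)$ is surjective then $f$ has a section.
\item If $M'$ is free and $\omega(f)$ is injective then $M$ is free.
\item If $H^1(B)=0$ then $M$ is free.
\item If $H^r(B)=0$ then every map $M\to B[r]$ is zero.
\end{enumerate}
\end{lmm}
\begin{proof}
For~(1) choose a graded subspace $V\subset\omega(M)$ mapping isomorphically to $\omega(M')$. The composition $B\otimes V\to M\to M'$ is an equivalence, because it becomes one after applying $\omega$. For~(2) choose a retraction of $\omega(f)$. It gives a map $M'\to B\otimes\omega(M)$ whose composition with $f$ is an equivalence.

For~(3) suppose that $M_{\le k-1}$ is free. Then $H^1(M_{\le k-1})=0$, so the extension~\eqref{cells} splits. Now use induction and pass to the colimit.

For~(4) notice that there are no non-zero maps from $M_{\le k}/M_{\le k-1}$ to $B[r]$. Hence $\Hom(M_{\le k},B[r])=0$ for every $k$, and the inverse system $\Hom(M_{\le k},B[r-1])$ has surjective transition maps. The Milnor sequence gives $\Hom(M,B[r])=0$.
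\end{proof}

\subsection{}\label{subsec:ghost}
We attach to $B$ an algebra $\Lambda$ which plays the role of its universal cover. Let $\Lambda^0:=B$. Given $\Lambda^s$ let $V^s:=H^1(\Lambda^s)$, a vector space with positive weights, and put
\begin{equation}
\Lambda^{s+1}:=\Lambda^s\otimes_{\Sym(V^s[-1])}\QQ,\qquad\Lambda:=\colim_s\Lambda^s.
\end{equation}
Then $H^1(\Lambda)=0$. If $\Lambda^s$ is a flat $B$-module then the map $V^s[-1]\to\Lambda^s\otimes_B\QQ$ is zero, and hence
\[
\Lambda^{s+1}\otimes_B\QQ\simeq(\Lambda^s\otimes_B\QQ)\otimes\Sym(V^s).
\]
It follows that $\Lambda$ is a flat $B$-module.

Now let $B\to A$ be a map of algebras, and let $\Lambda_A:=\Lambda\otimes_BA$.
\begin{dfn}\label{dfn:ghost}
A flat $A$-module is \emph{split} if its extension of scalars to $\Lambda_A$ is free. A map of $A$-modules is a \emph{ghost} if its extension of scalars to $\Lambda_A$ is zero.
\end{dfn}
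A tensor product of split modules is split. By Lemma~\ref{lmm:flat}(3), if $M$ is a flat $B$-module then $M\otimes_BA$ is split.
\begin{prp}\label{prp:ghost}
Suppose that $H^r(B)=0$ for some $r\ge1$. Then every composition of $r$ ghosts is zero.
\end{prp}
\begin{proof}
Let $\epsilon\colon J\to B$ be the fibre of $B\to\Lambda$. If $f\colon M\to M'$ is a ghost then its composition with $M'\to M'\otimes_B\Lambda$ is zero, so $f$ lifts to $M'\otimes_BJ$. By induction a composition of $r$ ghosts with target $M'$ factors through
\[
1\otimes\epsilon^{\otimes r}\colon M'\otimes_BJ^{\otimes r}\lra M',
\]
where the tensor powers are taken over $B$. The module $J[1]$ is flat, and hence so is $J^{\otimes r}[r]$. Lemma~\ref{lmm:flat}(4) gives $\epsilon^{\otimes r}=0$.
\end{proof}

\subsection{}\label{subsec:motives}
We will use the following standard facts.
\begin{enumerate}
\item[(M1)] If $X$ is a connected regular scheme, essentially of finite type over a field, then
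\[
A(X):=\bigoplus_qR\Gamma(X,\QQ(q))
\]
is an algebra, contravariant in $X$. It is homotopy invariant, it has localization triangles, and it takes filtered intersections of affine open subschemes to colimits. See~\cite{cisdeg}.
\item[(M2)] Let $E$ be a field. The category of $A(E)$-modules is equivalent, as a tensor category, to the localizing subcategory of rational motives over $E$ generated by the $\QQ(j)$. The motive $\QQ(j)$ corresponds to $A(E)(j)$. If the motive $M(X)$ of a smooth variety is a finite extension of shifted Tate motives, it corresponds to the $A(E)$-dual of $A(X)$. See~\cite{spitz,levine}. We identify the two categories.
\item[(M3)] For $n\ge1$ the Chern character
\[
K_n(E)_{\QQ}\lra\bigoplus_qH^{2q-n}(E,\QQ(q))
\]
is an isomorphism. For $q\ge1$ its $q$-th component is $(-1)^{q-1}/(q-1)!$ times the Hurewicz map to $H_n(\GL(E),\QQ)$ followed by evaluation of the universal Chern class $c_q$. See~\cite{gillet,bloch,riou}. Moreover $H^p(E,\QQ(q))=0$ for $p>q$.
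\end{enumerate}
Two consequences of~(M1) will be needed. First let $s_1,\ldots,s_n$ be regular functions on $X$ whose pairwise differences are invertible, and let $Y\subset\Aff^1_X$ be the complement of their graphs. Then
\begin{equation}\label{line}
A(Y)\simeq A(X)\oplus A(X)(-1)[-1]^{\oplus n}.
\end{equation}
A basis is given by $1$ and the classes of the units $z-s_i$, where $z$ is the coordinate on $\Aff^1$.

Next let $Y\subset\Aff^m_F$ be the complement of finitely many hyperplanes defined over a field $F$. Removing one hyperplane at a time, and using induction on $m$, we find that
\begin{equation}\label{arr}
A(Y)\text{ is a finite extension of modules }A(F)(-i)[-i]\text{ with }0\le i\le m.
\end{equation}
In particular the weight $i$ part of $A(Y)\otimes_{A(F)}\QQ$ is finite-dimensional and lies in degree $i$. For $i=1$ it is $(\cO(Y)^{\times}/F^{\times})\otimes\QQ$.

\section{Arrangements}\label{sec:arr}
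In this section and in the next one $E/F$ is an extension of infinite fields of degree $\delta$, and $A:=A(E)$. An \emph{arrangement complement} is the complement in $\Aff^m_E$ of finitely many hyperplanes defined over $E$. We will resolve the motives of suitable arrangement complements by split modules.

\subsection{Linearizing the extension}\label{subsec:U}
Regard $E$ as a vector space over $F$, and let $[a]\in\Sym_F(E)$ be the element of degree $1$ given by $a\in E$. Put
\begin{equation}
U:=\Spec\Bigl(\bigl(\Sym_F(E)/([1]-1)\bigr)\bigl[\,[a]^{-1}:a\in E^{\times}\bigr]\Bigr),\qquad B:=A(U).
\end{equation}
Thus $U$ is a filtered intersection of complements of hyperplanes in $\Aff^{\delta-1}_F$. By~\eqref{arr} we have
\begin{equation}\label{cdU}
H^p(B)=0\quad\text{if $H^{p-i}(A(F))=0$ for $0\le i\le\delta-1$.}
\end{equation}
The rule $[a]\mapsto a$ defines a morphism $\Spec E\to U$, and hence a map of algebras $B\to A$. From now on the words split and ghost refer to this map.

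\subsection{Towers}
\begin{dfn}
An arrangement complement $Y\subset\Aff^m_E$ is a \emph{tower} if $m=0$, or if in suitable affine coordinates
\begin{equation}\label{tower}
Y=\{(y,z)\in Y'\times\Aff^1\mid z\neq\ell_1(y),\ldots,z\neq\ell_n(y)\}.
\end{equation}
Here $Y'\subset\Aff^{m-1}_E$ is a tower, $n\ge0$, and the $\ell_i$ are affine functions whose pairwise differences are invertible on $Y'$.
\end{dfn}
\begin{lmm}\label{lmm:tower}
Let $Y\subset\Aff^m_E$ be an arrangement complement, with $m\ge1$, and let $x$ be a scheme-theoretic point of $Y$.
\begin{enumerate}
\item There is a non-zero $v\in E^m$ such that the line through $x$ with direction $v$ meets all the removed hyperplanes, in pairwise distinct points.
\item There is a tower in $\Aff^m_E$ which contains $x$ and is contained in $Y$.
\end{enumerate}
\end{lmm}
\begin{proof}
Let $f_i=0$ be the distinct hyperplanes. The affine functions $g_i:=f_i/f_i(x)$ are defined over the residue field of $x$. They are non-constant and pairwise distinct, and they equal $1$ at $x$. Hence their linear parts are non-zero and pairwise distinct. Since $E$ is infinite there is a non-zero $v\in E^m$ on which these linear parts take non-zero and pairwise distinct values. This proves~(1).

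Choose coordinates $(y,z)$ in which $v$ is the direction of the $z$-axis. The hyperplanes are graphs $z=\ell_i(y)$, and no difference $\ell_i-\ell_j$ with $i\neq j$ vanishes at the projection of $x$. By induction on $m$ there is a tower $Y'\subset\Aff^{m-1}_E$ containing this projection on which all the differences are invertible. The tower~\eqref{tower} proves~(2).
\end{proof}

\subsection{Paths}
Let $Y$ be an arrangement complement. A point of $Y(E)$ makes $A$ into an $A(Y)$-algebra. For $x_0,\ldots,x_i\in Y(E)$ we let
\begin{equation}
\Pi(Y;x_0,\ldots,x_i):=A\otimes_{A(Y)}\cdots\otimes_{A(Y)}A,
\end{equation}
with one factor for each point. It is the tensor product over $A$ of the algebras $\Pi(Y;x_{j-1},x_j)$, for $1\le j\le i$. Put
\begin{equation}
R_Y:=A(Y)\otimes_A\QQ,\qquad H_Y:=\QQ\otimes_{R_Y}\QQ.
\end{equation}
All points of $Y(E)$ induce the same augmentation of $R_Y$, and therefore
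\begin{equation}\label{omegapi}
\omega(\Pi(Y;x_0,\ldots,x_i))\simeq\QQ\otimes_{R_Y}\cdots\otimes_{R_Y}\QQ\simeq H_Y^{\otimes i}.
\end{equation}
Let $I_Y$ be the positive weight part of $R_Y$. For $k\ge1$ the bar construction gives a finite increasing filtration of $(H_Y)_k$ with quotients $(I_Y^{\otimes s})_k[s]$, where $1\le s\le k$. By~\eqref{arr} the $s$-th quotient is finite-dimensional and lies in degree $k-s$. Hence $(H_Y)_k$ is finite-dimensional, and there is an injection
\begin{equation}\label{symbol}
H^0(H_Y)_k\hookrightarrow H^1(R_Y)^{\otimes k}=\bigl((\cO(Y)^{\times}/E^{\times})\otimes\QQ\bigr)^{\otimes k}.
\end{equation}
It is natural for all morphisms of $E$-varieties between arrangement complements.
\begin{prp}\label{prp:paths}
If $Y$ is a tower then the $A$-module $\Pi(Y;x_0,\ldots,x_i)$ is flat and split.
\end{prp}
\begin{proof}
We may assume that $\dim Y\ge1$. We first show, by induction on $\dim Y$, that $H_Y$ lies in degree $0$. Write $Y$ as in~\eqref{tower}, and let $R'':=R_Y\otimes_{R_{Y'}}\QQ$. By~\eqref{line} the positive weight part of $R''$ lies in weight $1$ and degree $1$. Hence $H'':=\QQ\otimes_{R''}\QQ$ lies in degree $0$. Interchanging pushouts gives $H_Y\otimes_{H_{Y'}}\QQ\simeq H''$. By~\eqref{cells} the module $H_Y$ is therefore filtered with quotients $H_{Y'}\otimes H''_k$, and these lie in degree $0$. Flatness now follows from~\eqref{omegapi}.

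It remains to prove that $\Pi(Y;x,y)$ is split. Suppose first that $Y=\Aff^1_E\setminus\{a_1,\ldots,a_n\}$. Let $\widetilde Y\subset\Aff^1_U$ be the complement of the graphs of $[a_1],\ldots,[a_n]$. For distinct $a,b\in E$ the function
\begin{equation}
[a]-[b]=[a-b]
\end{equation}
is invertible on $U$. Thus the graphs are disjoint, and $[x]$, $[y]$ are sections of $\widetilde Y\to U$. By~\eqref{line} the natural map $A(\widetilde Y)\otimes_BA\to A(Y)$ is an equivalence. Using the two sections we get
\[
\Pi(Y;x,y)\simeq\bigl(B\otimes_{A(\widetilde Y)}B\bigr)\otimes_BA.
\]
The $B$-module in brackets is flat, by the computation of $H''$ above. Hence $\Pi(Y;x,y)$ is split.

Now let $Y$ be any tower. Let $L$ be its intersection with a line through $x$ as in Lemma~\ref{lmm:tower}(1), and let $L'$ be its intersection with a line containing $x$ and $y$. The map $\cO(Y)^{\times}/E^{\times}\to\cO(L)^{\times}/E^{\times}$ is injective. By~\eqref{symbol} so is $H_Y\to H_L$. Inserting $x$ as a middle point and restricting, we get a map
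\begin{equation}\label{twolines}
\Pi(Y;x,y)\lra\Pi(Y;x,x)\otimes_A\Pi(Y;x,y)\lra\Pi(L;x,x)\otimes_A\Pi(L';x,y).
\end{equation}
Apply $\omega$ and compose with the augmentation of $H_{L'}$: the result is the injection $H_Y\to H_L$. The target of~\eqref{twolines} is split. By Lemma~\ref{lmm:flat}(2), applied over $\Lambda_A$, so is the source.
\end{proof}

\subsection{Skeleta}\label{subsec:skeleta}
Fix an integer $w\ge0$. Let $M$ be an $A$-module with non-negative weights such that each $\omega(M)_k$ is finite-dimensional. Then $M_{\le w}$ is dualizable, and we let $M^{\circ}$ be its $A$-dual. The weights of $M^{\circ}$ are at least $-w$, and $\omega(M^{\circ})$ is dual to $\bigoplus_{k\le w}\omega(M)_k$. The construction commutes with extension of scalars, so $M^{\circ}$ is split if $M$ is.

A \emph{marked tower} is a pair $(Y,\Sigma)$, where $Y$ is a tower of dimension at most $w$ and $\Sigma\subset Y(E)$ is non-empty. A morphism of marked towers is a morphism of $E$-varieties which preserves the marked sets. For a marked tower we define a simplicial $A$-module by
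\begin{equation}
S_i(Y,\Sigma):=\bigoplus_{(x_0,\ldots,x_i)\in\Sigma^{i+1}}\Pi(Y;x_0,\ldots,x_i)^{\circ}.
\end{equation}
Its terms are split by Proposition~\ref{prp:paths}. It is covariant in $(Y,\Sigma)$, and it is augmented to $A(Y)^{\circ}$. The latter equals $M(Y)$, by~\eqref{arr} and~(M2).
\begin{lmm}\label{lmm:nerve}
The augmentation $|S_{\bullet}(Y,\Sigma)|\to M(Y)$ is an equivalence.
\end{lmm}
\begin{proof}
Both sides have weights at least $-w$, so we may apply $\omega$. By~\eqref{omegapi} the simplicial object $\omega(S_{\bullet}(Y,\Sigma))$ is the tensor product of two factors. The first is $\QQ[\Sigma^{\bullet+1}]$, whose realization is $\QQ$. The second is the dual of the part of weight at most $w$ of the cosimplicial Amitsur complex of $R_Y\to\QQ$. The map from $R_Y$ to the $s$-th partial totalization of that complex has as fibre the $(s+1)$-st tensor power of $I_Y$ over $R_Y$. This fibre has weights greater than $s$. Hence the second factor has realization $R_Y^{\vee}=\omega(M(Y))$.
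\end{proof}
Let $D\colon c\mapsto(Y_c,\Sigma_c)$ be a functor from a small category $\cI$ to marked towers. Taking the diagonal of the Bousfield--Kan construction we get a simplicial module
\begin{equation}\label{BK}
S_i(D):=\bigoplus_{c_0\to\cdots\to c_i}S_i(Y_{c_0},\Sigma_{c_0}),\qquad|S_{\bullet}(D)|\simeq\colim_{c\in\cI}M(Y_c).
\end{equation}
If $X$ is the realization of a simplicial module $S_{\bullet}$, we let $\sk_iX$ be the $i$-th skeleton of the underlying semi-simplicial object. Thus
\begin{equation}\label{sk}
\sk_{-1}X=0,\qquad\sk_iX/\sk_{i-1}X\simeq S_i[i],\qquad\colim_i\sk_iX\simeq X.
\end{equation}
\begin{prp}\label{prp:skeleta}
Let $T$ be the realization of a simplicial $A$-module $S_{\bullet}$ with split terms. Suppose that $H_i(\omega(T))=0$ for $i<b$. Then $\sk_iT\to\sk_{i+1}T$ is a ghost for $0\le i<b$.
\end{prp}
\begin{proof}
The complex $\omega(\sk_iT)$ is the chain complex of vector spaces
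\[
\omega(S_i)\lra\cdots\lra\omega(S_0).
\]
For $i<b$ its only homology is the space of $i$-cycles, and $\omega(S_{i+1})$ maps onto that space. Thus $(\sk_iT)[-i]$ is flat, and the attaching map $S_{i+1}\to(\sk_iT)[-i]$ is surjective after applying $\omega$. By Lemma~\ref{lmm:flat}(1) it acquires a section over $\Lambda_A$. Hence the next map in the triangle
\[
S_{i+1}[i]\lra\sk_iT\lra\sk_{i+1}T
\]
becomes zero over $\Lambda_A$.
\end{proof}

\section{Chern classes}\label{sec:chern}
We will prove the following result, and then deduce Theorem~\ref{thm:main}. The algebra $B$ is that of Subsection~\ref{subsec:U}.
\begin{prp}\label{prp:key}
Suppose that $H^r(B)=0$ for some $r\ge1$. Then $H^p(E,\QQ(q))=0$ for all $p\ge r$ and all $q$.
\end{prp}

\subsection{A Thom space}
Fix $p\ge r$. By~(M3) we may assume that $q\ge p$, so that $n:=2q-p$ is positive. Again by~(M3), it suffices to prove that
\begin{equation}\label{goal}
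\langle c_q(W),\alpha\rangle=0\quad\text{in }H^p(E,\QQ(q))
\end{equation}
whenever $N\ge q$, $W=E^N$ is the standard representation of the discrete group $G:=\GL_N(E)$, and $\alpha\in H_n(G,\QQ)$. Put
\begin{equation}
m:=N-q,\qquad V:=E^{m+1},\qquad P:=\PP(W\oplus V),\qquad a:=n+2m.
\end{equation}
Here $\PP$ denotes the space of lines, and $G$ acts trivially on $V$. Notice that
\begin{equation}\label{count}
2N-a=p.
\end{equation}
Consider the homotopy orbits
\begin{equation}
X:=M(\PP(V))_{hG}\simeq C_*(G,\QQ)\otimes M(\PP(V)),\qquad T:=\bigl(M(P)/M(P\setminus\PP(V))\bigr)_{hG}.
\end{equation}
By purity $M(P)/M(P\setminus\PP(V))\simeq M(\PP(V))(N)[2N]$. Since $\omega$ commutes with homotopy orbits, it follows that
\begin{equation}\label{connected}
H_i(\omega(T))=0\quad\text{for }i<2N.
\end{equation}
We have maps
\begin{equation}\label{three}
A(m)[a]\overset{\iota}{\lra}X\overset{\sigma}{\lra}T\overset{\tau}{\lra}A(N)[2N].
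\end{equation}
The map $\iota$ is the product of $\alpha$ and the fundamental class of $\PP(V)$. The map $\sigma$ is induced by the inclusion $\PP(V)\subset P$. The map $\tau$ is the $\GL_N$-equivariant class of $\PP(V)$ in cohomology with supports, restricted to $G$.

The normal bundle of $\PP(V)$ in $P$ is $W\otimes\cO(1)$. By the self-intersection formula $\tau\sigma$ is the class
\[
c_N(W\otimes\cO(1))=\sum_ic_i(W)h^{N-i},\qquad h:=c_1(\cO(1)).
\]
The push-forward of $h^{N-i}$ to $\Spec E$ is $1$ if $i=q$, and is zero otherwise. Therefore
\begin{equation}\label{chern}
\tau\sigma\iota=\pm\langle c_q(W),\alpha\rangle.
\end{equation}

\subsection{Covering by towers}
We apply Subsection~\ref{subsec:skeleta} with $w:=\dim P$. Let $\cI$ be the following category. Its objects are the open subsets $Y\subset P$ which are towers in the complement of some hyperplane. A morphism $Y\to Y'$ is an element $g\in G$ with $gY\subset Y'$. Let $\cI'\subset\cI$ be the full subcategory of those $Y$ which are disjoint from $\PP(V)$. Let $D$ and $D'$ be the functors $Y\mapsto(Y,Y(E))$ on $\cI$ and on $\cI'$.
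\begin{clm}\label{clm:cover}
We have $|S_{\bullet}(D)|\simeq M(P)_{hG}$ and $|S_{\bullet}(D')|\simeq M(P\setminus\PP(V))_{hG}$.
\end{clm}
\begin{proof}
Let $\Omega$ be $P$ or $P\setminus\PP(V)$. It is a union of complements of hyperplanes. By Lemma~\ref{lmm:tower}(2) the towers $Y\subset\Omega$ which contain a given point of $\Omega$ form a non-empty cofiltered poset, whose nerve is contractible. Hence the map from the homotopy colimit of all towers $Y\subset\Omega$ to $\Omega$ is an equivalence on sections over every local scheme. It therefore induces an equivalence of motives. Now take homotopy orbits and use~\eqref{BK}.
\end{proof}
Thus $T$ is the realization of $S_{\bullet}(D)/S_{\bullet}(D')$. The $i$-th term of this quotient is the sum of those summands in~\eqref{BK} whose chain does not lie in $\cI'$, so it is split. We use this presentation to define $\sk_iT$. By~\eqref{count}, \eqref{connected} and Proposition~\ref{prp:skeleta},
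\begin{equation}\label{pghosts}
\sk_aT\lra\sk_{2N}T\quad\text{is a composition of $p$ ghosts.}
\end{equation}

Next let $v_0,\ldots,v_m$ be the coordinates on $V$. For a non-empty subset $I\subset\{0,\ldots,m\}$ let
\[
Y_I:=\{v_i\neq0\text{ for all }i\in I\}\subset P,\qquad O_I:=Y_I\cap\PP(V).
\]
Both are products of copies of $\Aff^1$ and $\Aff^1\setminus\{0\}$, and hence are towers. The set $Y_I$ is $G$-invariant. The set $O_I$ is fixed pointwise by $G$, and it contains $e:=(1:\ldots:1)\in\PP(V)$.

Let $\cI_0$ be the product of the one-object category $G$ and the poset of the sets $I$, ordered by reverse inclusion. Let $D_0$ be the functor $I\mapsto(O_I,\{e\})$ on $\cI_0$. By Zariski descent $|S_{\bullet}(D_0)|\simeq X$, and we use this presentation to define $\sk_iX$. The functor $\cI_0\to\cI$ given by $I\mapsto Y_I$, together with the inclusions $O_I\subset Y_I$, defines a simplicial map
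\[
S_{\bullet}(D_0)\lra S_{\bullet}(D)/S_{\bullet}(D')
\]
whose realization is $\sigma$. In particular $\sigma$ is compatible with the skeleta.
\begin{clm}\label{clm:lift}
The map $\iota$ factors through $\sk_aX$.
\end{clm}
\begin{proof}
Let $Z:=X/\sk_aX$, and let $o\in\Hom(A(m)[a],Z)$ be the image of $\iota$. We must show that $o=0$.

Let $\psi$ be the endomorphism of $\PP(V)$ which squares the coordinates. It preserves each $O_I$ and fixes $e$, so it acts on $S_{\bullet}(D_0)$ and on $Z$. It has degree $2^m$, and hence $\psi o=2^mo$. On the other hand $\psi$ acts as multiplication by $2$ on $\cO(O_I)^{\times}/E^{\times}$. By~\eqref{omegapi} and~\eqref{symbol} it acts as $2^j$ on $\omega(S_i(D_0))_{-j}$, and therefore on the homology of $\omega(Z)_{-j}$.

By~\eqref{sk} we have $H_i(\omega(Z))=0$ for $i\le a$. By~\eqref{cells} the module $Z$ has a finite filtration, compatible with $\psi$, with quotients $A\otimes\omega(Z)_{-j}$ for $0\le j\le w$. We have
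\[
\Hom\bigl(A(m)[a],A\otimes\omega(Z)_{-j}\bigr)=\bigoplus_{i>a}H^{i-a}(E,\QQ(j-m))\otimes H_i(\omega(Z))_{-j}.
\]
This group vanishes for $j\le m$, and $\psi$ acts on it as $2^j$. It follows that $\prod_{m<j\le w}(\psi-2^j)$ annihilates $\Hom(A(m)[a],Z)$. Since $\psi o=2^mo$ we get $o=0$.
\end{proof}

\subsection{The proof}
By Claim~\ref{clm:lift} the map $\sigma\iota$ factors as
\[
A(m)[a]\lra\sk_aX\lra\sk_aT\lra\sk_{2N}T\lra T.
\]
Since $p\ge r$, the third arrow is zero by~\eqref{pghosts} and Proposition~\ref{prp:ghost}. Hence~\eqref{goal} follows from~\eqref{chern}. This proves Proposition~\ref{prp:key}.

We now prove Theorem~\ref{thm:main}. If $F$ is finite then $\cd E=0$ by~\cite{quillen}, and there is nothing to prove. Suppose that $F$ is infinite. We first apply Proposition~\ref{prp:key} to the trivial extension $F/F$, for which $U=\Spec F$. It gives $H^p(A(F))=0$ for all $p\ge r$. Returning to $E/F$, we get $H^{r+\delta-1}(B)=0$ from~\eqref{cdU}. A second application of Proposition~\ref{prp:key} gives $H^p(E,\QQ(q))=0$ for all $p\ge r+\delta-1$. If $\cd F$ is finite, the choice $r=\cd F+1$ gives the inequality for $\cd E$.
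\qed

\section{Curves and surfaces}\label{sec:appl}
We will apply Theorem~\ref{thm:main} to finite extensions of $k(t)$, where $k$ is an algebraic extension of a global field. Such a $k$ satisfies $\cd k\le1$. Indeed for a number field the groups $K_{2q}\otimes\QQ$ vanish for $q\ge1$, and $K_{2q-1}\otimes\QQ$ is pure of weight $q$, see~\cite{borel,delgon}. For a global function field $K_n\otimes\QQ=0$ for $n\ge2$, see~\cite{harder}. The localization sequence of $\Aff^1_k$ reads
\[
H^p(k,\QQ(q))\lra H^p(k(t),\QQ(q))\lra\bigoplus_xH^{p-1}(k(x),\QQ(q-1)),
\]
where $x$ runs through the closed points. Hence $\cd k(t)\le2$, and Theorem~\ref{thm:main} gives
\begin{equation}\label{kronecker}
\cd E\le[E:k(t)]+1
\end{equation}
for every finite extension $E$ of $k(t)$. In particular $\cd E$ is finite for every finitely generated field of Kronecker dimension $2$.

\subsection{Curves over number fields}
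We prove Theorem~\ref{thm:curves}. The assertion about $k(C)$ is~\eqref{kronecker}. In the exact sequence
\begin{equation}\label{loccurve}
\bigoplus_xH^{p-2}(k(x),\QQ(q-1))\lra H^p(C,\QQ(q))\lra H^p(k(C),\QQ(q)),
\end{equation}
where $x$ runs through the closed points of $C$, the first term vanishes for $p\ge4$. Since $\delta+2\ge4$ the theorem follows.
\qed

Next we prove Corollary~\ref{crl:hyp}. After a finite extension of $k$ the curve $C$ is a double cover of $\PP^1$. Such an extension is injective on rational motivic cohomology, so $\cd C\le3$ by Theorem~\ref{thm:curves}. On the other hand the push-forward
\[
H^3(C,\QQ(2))\lra H^1(k,\QQ(1))=k^{\times}\otimes\QQ
\]
sends the product of a closed point $x$ and $u\in k^{\times}$ to $\deg(x)\cdot u$. Hence $H^3(C,\QQ(2))\neq0$.
\qed
\begin{expl}
Theorem~\ref{thm:main} may be applied one step at a time. Suppose that $C\to\PP^1$ is a composition of maps of degrees $\delta_1,\ldots,\delta_s\ge2$, with $s\ge1$. Using~\eqref{loccurve} we get
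\[
\cd C\le2+\sum_{i=1}^s(\delta_i-1).
\]
For instance the Fermat curve of degree $2^s$ satisfies $\cd C\le s+2$.
\end{expl}

\subsection{Surfaces over finite fields}
We prove Theorem~\ref{thm:surfaces}. Let $\FF$ be the base field, and let $E$ be the function field of $X$. It has degree $\delta$ over $\FF(s)(t)$, so $\cd E\le\delta+1$ by~\eqref{kronecker}. The coniveau spectral sequence filters $H^p(X,\QQ(q))$ by subquotients of
\[
H^p(E,\QQ(q)),\qquad\bigoplus_{x\in X^{(1)}}H^{p-2}(\FF(x),\QQ(q-1)),\qquad\bigoplus_{x\in X^{(2)}}H^{p-4}(\FF(x),\QQ(q-2)).
\]
By~\cite{harder} and~\cite{quillen} the last two groups vanish if $q\ge3$, and also if $p\ge5$. The theorem follows, with $\cd X\le\max\{4,\delta+1\}$.
\qed
\begin{rmk}
To continue to Kronecker dimension $3$ one would need $\cd\QQ(s,t)$ to be finite. By localization this amounts to a bound in~\eqref{kronecker}, for $k=\QQ$, which does not depend on $E$. Our argument does not give such a bound.
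\end{rmk}

\end{document}
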